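\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newenvironment{edesc}{\refstepcounter{equation}\begin{enumerate}
\renewcommand{\labelenumi}{{\rm(\theequation\alph{enumi})}}}{\end{enumerate}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\sH}{\mathcal H}\newcommand{\sT}{\mathcal T}
\newcommand{\sP}{\mathcal P}\newcommand{\sX}{\mathcal X}
\newcommand{\sA}{\mathcal A}\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}\newcommand{\sO}{\mathcal O}
\newcommand{\bfC}{\mathbf C}\newcommand{\bz}{\mathbf z}
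\newcommand{\tG}{\tilde G}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inn}{Inn}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\dv}{div}
\let\phi=\varphi

\begin{document}

\title[General type in Modular Towers]{Period maps, triangle covers\\ and general type for high levels of a Modular Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite group $G$, a prime $p$ dividing its order and $r\ge4$ conjugacy classes of order prime to $p$ determine a Modular Tower, a sequence of moduli spaces of dimension $r-3$. Bailey and Fried conjectured that all components at high levels have general type, and proved this in examples with $r=4$. We decide the question for every $r$.

Assume no class lies in a normal subgroup of order prime to $p$; the conjecture is false without this. Then it holds for $r\ge4$ if $p=2$, for $r\ge5$ if $p=3$, and for $r\ge7$ if $p\ge5$. For each remaining pair $(p,r)$ there is a counterexample. We classify the systems of components that can cause failure. They come from triangle groups or from hypergeometric equations with finite monodromy, and none is defined over a number field. So, for components whose definition fields have bounded degree, the conjecture holds for all $p$ and all $r\ge4$.
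\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview, the Main Conjecture and preliminaries}

For $p$ an odd prime, the modular curve $Y_1(p^{k+1})$ parametrizes dihedral covers of the sphere with four involutions as branch cycles. Its genus tends to infinity with $k$. Fried's Modular Towers \cite{Fr95} allow any finite group and any number of branch points. This paper determines when the growth persists.

Let $G$ be a finite group and $p$ a prime dividing $|G|$. Let $\tG$ be the universal $p$-Frattini cover of $G$. Put $F_0=\ker(\tG\to G)$, let $F_{k+1}=\Phi(F_k)$ be the Frattini subgroup of $F_k$, and put $G_k=\tG/F_k$. Let $\bfC=(\mathrm C_1,\dots,\mathrm C_r)$, $r\ge4$, be $p'$ conjugacy classes of $G$. They lift uniquely to $p'$ classes of each $G_k$. Level $k$ of the \emph{Modular Tower} is the reduced inner Hurwitz space
$$\sH_k=\sH(G_k,\bfC)^{\mathrm{in},\mathrm{rd}}.$$
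Its points are connected $G_k$-covers of $\bP^1_z$ with $r$ unordered branch points and branch cycles in $\bfC$, modulo $\PGL_2(\bC)$. The levels, and the maps between them, are defined over one number field $K_0$ \cite{FV91}. A \emph{component} is a geometric component. Its \emph{definition field} is the fixed field of its stabilizer in the absolute Galois group of $K_0$.

The Main Conjecture of Bailey and Fried \cite[\S1.1, Prob.~1.1]{BF02} concerns centerless $p$-perfect $G$. It asserts that for $k$ large every component of $\sH_k$ has general type. Their main theorem is the case $G=A_5$, $p=2$, with four classes of 3-cycles. There level 1 has two components, of genus 12 and 9 \cite[Cor.~8.3, Thm.~9.1]{BF02}.

\subsection{Summary of results}

Let $O_{p'}(G)$ be the largest normal $p'$ subgroup of $G$. Outside App.~\ref{appA} we assume:
\begin{equation}\label{hyp}
\text{No class of $\bfC$ lies in $O_{p'}(G)$.}
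\end{equation}
For $G$ simple this says only that the classes are nontrivial. App.~\ref{appA} shows that \eqref{hyp} is needed, and describes what happens without it. We allow $G$ to have a center. It is automatically $p$-perfect if $\sH_0\neq\emptyset$. Put
$$r(2)=4,\qquad r(3)=5,\qquad r(p)=7\ \text{ for }p\ge5.$$

\begin{thm}\label{main}
\begin{enumerate}
\item[(a)] If $r\ge r(p)$, then for $k$ large every component of $\sH_k$ has general type.
\item[(b)] Let $r\ge4$ and $\delta\ge1$ be arbitrary. For $k$ large, every component of $\sH_k$ whose definition field has degree at most $\delta$ has general type.
\item[(c)] If $4\le r<r(p)$, there is a centerless $p$-perfect $G$ with $O_{p'}(G)=1$, and there are $r$ nontrivial $p'$ classes, for which every level has a unirational component. For $p=3$, $r=4$ one may take $G=A_5$, with each class of 5-cycles appearing twice.
\end{enumerate}
\end{thm}

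Behind this is a dichotomy for \emph{branches}: sequences of components $\sH'_k\subset\sH_k$, $k\ge0$, each mapping onto the previous one. Let $\Pi$ be the fundamental group of an $r$-punctured sphere. By compactness, each branch comes from a homomorphism $\phi:\Pi\to\tG$ with dense image that sends classical generators to $\bfC$. That is, $\sH'_k$ is the component through $\phi_k=\phi\bmod F_k$.

Let $N$ be the largest finite normal subgroup of $\tG$. It is trivial if $O_{p'}(G)$ is. Denote the fractional part of $x$ by $\langle x\rangle$.

\begin{defn}\label{types}
A branch is \emph{stationary} if $\sH'_{k+1}\to\sH'_k$ is an isomorphism for all large $k$.

Suppose $F_0\cong\bZ_p$. Then $G$ acts on $F_0$ through a cyclic group of order $d$, with generator $\zeta$, and $\mathrm C_i$ acts as $\zeta^{a_i}$. The branch has \emph{Schwarz type} if $\sum_{i=1}^r\langle ca_i/d\rangle\in\{1,r-1\}$ for every $c$ prime to $d$.

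Suppose $F_0$ is nonabelian. The branch has \emph{triangle type} if, for some position of the branch points, the following holds. The $\tG/N$-cover given by $\phi$ is the pullback of a $\tG/N$-cover branched over $0,1,\infty$ by a rational function $f$ with
$$|f^{-1}\{0,1,\infty\}|=r+\deg(f)-1.$$
\end{defn}

\begin{thm}\label{dich}
A branch is stationary if and only if it has Schwarz type or triangle type. If it is not stationary, $\sH'_k$ has general type for all large $k$. If it is stationary, then $r<r(p)$, and the definition fields of the $\sH'_k$ have unbounded degree.
\end{thm}

We get no explicit level in Thm.~\ref{main}, and we do not prove that rational points disappear for $r\ge5$ (App.~\ref{appB}).

\subsection{Earlier work and the method}

\subsubsection{Four branch points}
Fried \cite{Fr06} recast the problem for branches defined over a number field, and related genus growth to cusps. Cadoret and Tamagawa \cite{CT12} proved, for $r=4$ and all $G$, that high levels have no points over a given number field. They showed that the genus grows in towers of $p$-power torsion points of an abelian scheme over a curve, unless the points come from its isotrivial part. The case $r=4$ of Thm.~\ref{main}(b) is essentially theirs. So is the use of $p$-adic analytic sets to bound fixed points of local monodromy. See \cite{CT13} for gonality, \cite{JSX26} for another proof, and \cite{De26} for a recent survey.

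\subsubsection{Higher dimension}
Covers of a fixed variety given by \emph{full} level structures are eventually of general type when the period map is generically finite \cite{AV18,Br20}. Covers given by a torsion point have been treated for Hilbert modular varieties \cite{BT18,Me26}. We know no earlier general type theorem for arbitrary Modular Towers with $r\ge5$.

There are two obstacles. First, ramification over some boundary divisors can stay bounded all the way up the tower. The criterion of \S\ref{secGT} allows for this. Second, the abelian varieties whose torsion the tower sees may have fewer than $r-3$ moduli. Torsion points alone then cannot make the levels of general type. We use the abelianizations of all the $F_j$ at once (\S\ref{secPer}). If every one has too few moduli, \S\ref{secSch} and \S\ref{secTri} identify the branch. In the nonabelian case the tool is Arapura's theorem \cite{Ar97}, which produces maps to curves from cohomology jump loci.

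\subsubsection{The exceptional families}
Both types occur in the theory of algebraic solutions of differential equations. Schwarz type is the condition for a Lauricella hypergeometric system to have finite monodromy, and the bound $r\le6$ is known there \cite{CW92,CM16}. Pullbacks from triangle groups give algebraic solutions of Painlev\'e VI and of Garnier systems, by the method of Doran \cite{Do01} and Kitaev. Diarra \cite{Di13} classified the latter, again with $r\le6$. The rational functions of \S\ref{secEx} come from that literature. We include short proofs of both bounds.

\subsection{Frattini covers}
We use these standard facts \cite[\S3.3]{BF02}.
\begin{edesc}
\item $F_0$ and a $p$-Sylow of $\tG$ are free pro-$p$ groups of finite positive rank.
\item So finite subgroups of $\tG$ have order prime to $p$ and inject into $G$.
\item Any lifts to $\tG$ of generators of $G$ generate $\tG$ topologically.
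\end{edesc}
In particular $N$ exists and maps into $O_{p'}(G)$. By \eqref{hyp}, no branch cycle of $\phi$ lies in $N$. Put
$$I_j=\Hom(F_j,\bZ_p)\otimes\bQ_p.$$
Conjugation makes this a $G_j$-module.

\begin{lem}\label{gp}
Suppose $F_0$ is nonabelian. For $j'\ge j$, $I_{j'}$ contains the regular representation of $F_j/F_{j'}$. A normal subgroup of $\tG$ acting trivially on $I_j$ for all $j\ge1$ lies in $N$.

Suppose $F_0\cong\bZ_p$ and $\phi$ exists. Then, in Def.~\ref{types}, $d$ divides $p-1$ and divides no $a_i$.
\end{lem}

\begin{proof}
Let $F_j$ have rank $e\ge2$, and put $\Delta=F_j/F_{j'}$. The exact sequence
$$0\to F_{j'}^{\ab}\to\bZ_p[\Delta]^e\to\bZ_p[\Delta]\to\bZ_p\to0$$
gives Gasch\"utz's formula $I_{j'}\cong\bQ_p\oplus\bQ_p[\Delta]^{e-1}$. So a normal subgroup acting trivially on all $I_j$ meets $F_0$ trivially, and is finite.

Now let $F_0\cong\bZ_p$. As $p'$ elements generate $G$, $d$ is prime to $p$, and so divides $p-1$. The centralizer of $F_0$ in $\tG$ has a central subgroup of finite index. By Schur's theorem its commutator subgroup is finite, so its torsion elements form a subgroup. This is finite and normal in $\tG$, hence lies in $N$. So no branch cycle centralizes $F_0$.
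\end{proof}

\section{A branch and its period maps}\label{secPer}

From here through \S\ref{secEnd}, fix a branch and $\phi:\Pi\to\tG$ defining it.

\subsection{Components as quotients of Teichm\"uller space}
Let $\sT$ be the Teichm\"uller space of the $r$-punctured sphere. Let $\Gamma$ be the group of automorphisms of $\Pi$ induced by orientation preserving homeomorphisms fixing the base point. So $\Gamma/\Inn(\Pi)$ is the mapping class group. The kernel $Q$ of the action of $\Gamma$ on $\sT$ contains $\Inn(\Pi)$, with index 4 if $r=4$ and index 1 otherwise. Then
$$\sH'_k=\sT/\Gamma_k,\qquad \Gamma_k=\{\gamma\in\Gamma\mid\phi_k\circ\gamma=\phi_k\}.$$
This is a normal variety. Its degree over $\sT/\Gamma$ is $(\Gamma:Q\Gamma_k)$, which is within a factor 4 of the length of the orbit of the conjugacy class of $\phi_k$. Therefore:
\begin{equation}\label{stat}
\text{The branch is stationary}\iff\text{the conjugacy class of $\phi$ has finite $\Gamma$-orbit.}
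\end{equation}

For $t\in\sT$, $\phi_j$ defines a cover $X_{j,t}\to\bP^1_z$. Write $X_j$ for the underlying compact surface and $H_j=H^1(X_j,\bQ)$. The actions of $\Gamma_j$ and $G_j$ on $H_j$ commute. As $t$ varies, $H_j$ carries a $\Gamma_j$-equivariant polarized variation of Hodge structure.

Branch cycles have the same order at all levels, so $X_k\to X_j$ is unramified for $k\ge j$. Thus $\phi$ maps $\pi_1(X_j)$ onto a dense subgroup of $F_j$, and we regard $I_j$ as a subspace of $H_j\otimes\bQ_p$. Let $v_j$ be a basis of $\Hom(F_j,\bZ_p)$, viewed as a tuple of classes in $H^1(X_j,\bZ_p)$. Since $F_j/F_k$ maps onto $F_j^{\ab}/p^{k-j}$,
\begin{equation}\label{cong}
\Gamma_k\text{ fixes }v_j\bmod p^{k-j}.
\end{equation}

\subsection{The part of the cohomology that the tower sees}
We use three facts about a polarized integral variation of weight one on a smooth quasi-projective variety. Its monodromy is semisimple. The invariants in it, and in its endomorphisms, form constant Hodge substructures; this is the \emph{theorem of the fixed part} (\cite[\S4]{De71}, \cite[\S7]{Sc73}). After adding a level 3 structure, its period map is an algebraic morphism to a fine moduli space of polarized abelian varieties \cite{Bo72}.

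\begin{prop}\label{Vj}
There are integers $k(j)\ge j$, increasing with $j$, and rational subvariations $V_j\subset H_j$, stable under $G_j$ and $\Gamma_{k(j)}$, with $I_j\subset V_j\otimes\bQ_p$ and the following properties. Let $\Lambda_j$ be the image of $\Gamma_{k(j)}$ in $\GL(V_j)$, and $\Omega_{j,k}$ the $\Lambda_j$-orbit of $v_j\bmod p^{k-j}$.
\begin{edesc}\label{Vprop}
\item $Q\cap\Gamma_{k(j)}$ acts trivially on $V_j$.
\item For $1\ne\lambda\in\Lambda_j$, the proportion of points of $\Omega_{j,k}$ fixed by $\lambda$ tends to $0$ as $k\to\infty$.
\item An element of $\Gamma_{k(j+1)}$ trivial on $V_{j+1}$ is trivial on $V_j$.
\end{edesc}
\end{prop}

\begin{proof}
Let $W_{j,k}$ be the smallest subspace of $H_j$ whose $\bQ_p$-span contains $\Gamma_kI_j$. It is $\Gamma_k$-stable and decreases with $k$. The image of $Q\cap\Gamma_k$ in $\GL(H_j)$ also decreases. It is finite, as it preserves a polarized integral Hodge structure. Choose $k(j)$ so that both are constant for $k\ge k(j)$, and put $W_j=W_{j,k(j)}$.

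Let $V_j$ be the sum of those isotypic components of the semisimple $\Gamma_{k(j)}$-module $H_j$ that meet $W_j$ nontrivially. It is $G_j$-stable, and $\Gamma_{k(j)}$ has the same kernel on $V_j$ as on $W_j$. Apply the theorem of the fixed part on a finite cover. It shows that the commutant of $\Gamma_{k(j)}$ is a Hodge substructure of $\End(H_j)$ at each $t$. The circle defining the Hodge structure is connected, so it fixes the central idempotents of this algebra. Hence $V_j$ is a subvariation.

By \eqref{cong}, the image of $Q\cap\Gamma_{k(j)}$ fixes $v_j$ modulo every power of $p$. Being normal, it fixes the whole orbit $\Gamma_{k(j)}v_j$, and so $W_j$. This gives (\ref{Vprop}a). Under pullback $I_j\subset I_{j+1}$, so $W_j\subset W_{j+1}$. This gives (\ref{Vprop}c).

For (\ref{Vprop}b), let $\bar\Lambda$ be the $p$-adic closure of $\Lambda_j$, a compact $p$-adic Lie group. The proportions decrease to the Haar measure of
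$$\{g\in\bar\Lambda\mid\lambda gv_j=gv_j\}.$$
This is the zero set of an analytic map. If it has positive measure, it contains a coset $g_0O$ with $O$ an open subgroup and $g_0\in\Lambda_j$. The set $Ov_j$ is open in $\bar\Lambda v_j$, so by \eqref{cong} it contains $\Gamma_kv_j$ for $k$ large. The fixed space of $g_0^{-1}\lambda g_0$ is rational, so it contains $W_{j,k}=W_j$. Thus $\lambda=1$.
\end{proof}

Let $\sP_j$ be the period map of $V_j$, a holomorphic map from $\sT$ to a Siegel space. Call the branch \emph{degenerate} if no $\sP_j$ is an immersion at any point.

\section{Few fixed points give general type}\label{secGT}

\begin{prop}\label{crit}
Let $S$ be a smooth connected quasi-projective complex variety of dimension $n\ge1$. Suppose it carries a polarized integral variation of weight one whose period map is generically immersive. Let $\Lambda$ be the monodromy group. Let $\Omega_k$ be finite transitive $\Lambda$-sets such that, for each $1\ne\lambda\in\Lambda$, the proportion of points of $\Omega_k$ fixed by $\lambda$ tends to $0$. Then the cover $S_k\to S$ with fiber $\Omega_k$ has general type for $k$ large.
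\end{prop}

The proof takes up the next two subsections. Its Hodge theoretic input is this theorem (\cite{Zu00}, \cite{BC20}). If $Y$ is smooth projective, $D$ is a normal crossings divisor, and $Y\setminus D$ carries a polarized variation with generically immersive period map, then $K_Y+D$ is big.

\subsection{A pluricanonical form with controlled poles}
A \emph{valuation} here is the order of vanishing along a prime divisor on some normal birational model. For a valuation $u$ of $\bC(S)$, let $T_u\in\Lambda$ be the local monodromy, defined up to conjugacy.

Fix a smooth projective compactification $Y_0$ of $S$. Given a divisor $A$ on $Y_0$ and a nonzero rational $m$-canonical form $\eta$, put
$$\alpha(u)=1+\frac{\ord_u(\eta)-u(A)}m.$$
Use the same formula on finite extensions of $\bC(S)$, after pulling back. Each valuation $w$ of such an extension lies over some $u$, with some ramification index $e$. The Hurwitz formula says
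\begin{equation}\label{hur}
\alpha(w)=e\,\alpha(u).
\end{equation}

\begin{lem}\label{form}
We may choose $\eta$, and $A$ ample, so that the following hold.
\begin{edesc}\label{al}
\item $\alpha(u)>0$ for all $u$.
\item If $e\ge1$ and $T_u^e=1$, then $e\,\alpha(u)\ge1$.
\item $\alpha(u)\ge1$ for all but finitely many $u$.
\end{edesc}
\end{lem}

\begin{proof}
The kernel $\Lambda'$ of reduction of $\Lambda$ modulo 3 is torsion free. Let $S'\to S$ be the corresponding cover, with group $\Delta=\Lambda/\Lambda'$. It maps to a fine moduli space $\sA$ of abelian varieties. Choose a smooth projective model $Y'$ of $S'$ mapping to $Y_0$ and to a projective compactification $\bar\sA$, so that the preimage $D$ of $\bar\sA\setminus\sA$ is a reduced normal crossings divisor. Then $K_{Y'}+D$ is big. Let $A_0$ be ample on $Y_0$. By Kodaira's lemma there is an $m_0$-canonical form $\omega$ on $Y'$ with
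$$\dv(\omega)\ge A_0-(m_0-1)D.$$

Let $\alpha_0$ be the function attached to $(\omega,A_0)$. If a valuation $w$ has discrepancy $\kappa\ge0$ over $Y'$, then
$$\alpha_0(w)\ge\bigl(1+\kappa-w(D)\bigr)+w(D)/m_0.$$
The first term is nonnegative, because $D$ has normal crossings. So $\alpha_0(w)>0$, and $\alpha_0(w)\ge1$ if $w(D)=0$. If the local monodromy at $w$ is trivial, the generic abelian variety has good reduction at $w$, and then $w(D)=0$.

Take $\eta=\prod_{\delta\in\Delta}\delta^*\omega$, $m=m_0|\Delta|$ and $A=|\Delta|A_0$. The form $\eta$ descends to $S$, and $\alpha(w)$ is the mean of $\alpha_0$ over the conjugates of $w$. With \eqref{hur} this gives (\ref{al}a). Suppose $T_u$ has finite order $e$. As $\Lambda'$ is torsion free, each $w$ over $u$ has ramification index $e$ and trivial local monodromy. This gives (\ref{al}b).

Finally, $\alpha$ is the log discrepancy function of the pair $(Y_0,(A-\dv(\eta))/m)$. By (\ref{al}a) this pair is Kawamata log terminal; its boundary need not be effective. Such a pair has only finitely many valuations of log discrepancy less than 1 \cite[Prop.~2.36]{KM98}.
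\end{proof}

\subsection{Removing the poles on high covers}
Let $u_1,\dots,u_s$ be the valuations with $\alpha<1$. Choose a smooth projective model $Y\to Y_0$ on which they are divisors $E_1,\dots,E_s$. Arrange that the $E_i$ and the preimage of $Y_0\setminus S$ lie in a simple normal crossings divisor. On $Y$ the divisor $A$ is nef and big. Let $\pi:Y_k\to Y$ be the normalization in $\bC(S_k)$, of degree $d_k=|\Omega_k|$.

Call a component of $\pi^{-1}(E_i)$ \emph{short} if its ramification index $e$ satisfies $e\,\alpha(u_i)<1$. By (\ref{al}a) only finitely many $e$ qualify, and by (\ref{al}b) each has $T_{u_i}^e\ne1$. Let $Z_i$ be the part of the divisor $\pi^*E_i$ supported on short components. Its degree over $E_i$ counts the points of $\Omega_k$ in cycles of $T_{u_i}$ of those lengths. So the hypothesis gives
\begin{equation}\label{short}
\deg(Z_i/E_i)/d_k\to0.
\end{equation}
By Abhyankar's lemma, $Y_k$ is locally a quotient of a Kummer cover. So $\pi^{-1}(E_i)$ is locally irreducible, and its components are disjoint. Hence $Z_i$ is Cartier, and $\sO(Z_i)$ and $\pi^*\sO(E_i)$ agree on $Z_i$.

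Let $a\ge1$. Suppose $g\in H^0(Y_k,a\pi^*A)$ vanishes along every $amZ_i$. Regard $g$ as a rational function. For any valuation $w$ of $\bC(S_k)$,
$$\ord_w(g\eta^a)=am\bigl(\alpha(w)-1\bigr)+\bigl(w(g)+a\,w(A)\bigr).$$
The second term is nonnegative. By \eqref{hur}, the first is negative only if $w$ is a short component. It then exceeds $-am$, while the second is at least $am$. So $g\eta^a$ is a regular $am$-canonical form on any smooth projective model of $S_k$.

It remains to count such $g$. Fix $L$ on $Y$ with $L$ and all $L+E_i$ very ample. For $0\le l<am$, the difference
$$a(A+mL)-(aA-lE_i)=(am-l)L+l(L+E_i)$$
is base point free. So the number of conditions for vanishing along $amZ_i$ is at most
$$\sum_{l=0}^{am-1}h^0\bigl(Z_i,\pi^*(aA-lE_i)\bigr)\le am\,h^0\bigl(Z_i,a\pi^*(A+mL)\bigr).$$
Fix $k$ and let $a\to\infty$. By asymptotic Riemann--Roch, the space of these $g$ has dimension at least
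$$\frac{a^n}{n!}\Bigl(d_kA^n-nm\sum_{i=1}^s\deg(Z_i/E_i)\,(A+mL)^{n-1}\!\cdot E_i\Bigr)+O(a^{n-1}).$$
For $k$ large, \eqref{short} makes the coefficient of $a^n$ positive. This proves Prop.~\ref{crit}. \qed

\subsection{Application to a branch}

\begin{cor}\label{nondeg}
A nondegenerate branch is not stationary, and $\sH'_k$ has general type for $k$ large.
\end{cor}

\begin{proof}
Let $\sP_j$ be generically immersive. Let $S\subset\sH'_{k(j)}$ be the dense Zariski open set over which $\Gamma_{k(j)}/(Q\cap\Gamma_{k(j)})$ acts freely. By (\ref{Vprop}a), $V_j$ descends to $S$, with monodromy group $\Lambda_j$. By (\ref{Vprop}b), Prop.~\ref{crit} applies to the sets $\Omega_{j,k}$. By \eqref{cong}, the preimage of $S$ in $\sH'_k$ is a finite cover of $S_k$. So it has general type for $k$ large.

As $\sP_j$ is nonconstant, $\Lambda_j$ is infinite, by the theorem of the fixed part. If $|\Omega_{j,k}|$ were bounded, a finite index subgroup would act trivially on every $\Omega_{j,k}$, contrary to (\ref{Vprop}b). So the branch is not stationary.
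\end{proof}

\section{Dihedral-like towers and finite hypergeometric monodromy}\label{secSch}

\begin{prop}\label{schwarz}
Assume $F_0\cong\bZ_p$. A degenerate branch has Schwarz type. A branch of Schwarz type is stationary, and has $r<r(p)$.
\end{prop}

The next two subsections give the proof.

\subsection{Eigenspaces of a cyclic cover}
Choose $z$ so that all branch points $z_i$ are finite. The action of $G$ on $F_0$ cuts out the subcover $y^d=\prod(z-z_i)^{a_i}$ of $X_0$. For $c\in(\bZ/d)^*$ put $\mu_c=\sum_i\langle ca_i/d\rangle$. By Lem.~\ref{gp}, $\mu_c+\mu_{-c}=r$.

The faithful characters of this cyclic group give eigenspaces $\sE_c\subset H^1(X_0,\bC)$. Index them so that $\sE_c^{1,0}$ consists of the forms
$$P(z)\prod_{i=1}^r(z-z_i)^{-\langle ca_i/d\rangle}\,dz,\qquad\deg(P)\le\mu_c-2.$$
Then $\sE_c^{0,1}$ is dual to $\sE_{-c}^{1,0}$. For $\xi$ tangent to $\sT$, the derivative of the Hodge filtration is a map $\theta_\xi:\sE_c^{1,0}\to\sE_c^{0,1}$. The map $\xi\mapsto\theta_\xi$ is dual to multiplication of forms:
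\begin{equation}\label{mult}
\sE_c^{1,0}\otimes\sE_{-c}^{1,0}\to T^*\sT=\Bigl\{\frac{R(z)\,dz^2}{\prod(z-z_i)}\Bigm|\deg(R)\le r-4\Bigr\},\qquad R=PP'.
\end{equation}

Suppose the branch does not have Schwarz type. Choose $c$ with $2\le\mu_c\le r-2$. Both factors in \eqref{mult} are then nonzero, and \eqref{mult} is onto. So $\xi\mapsto\theta_\xi$ is injective. Also, a product of nonzero polynomials is nonzero. So for each $0\ne\omega\in\sE_c^{1,0}$ the vectors $\theta_\xi(\omega)$ span $\sE_c^{0,1}$.

Intersect $\sE_c$ with $V_0\otimes\bC$ and with its orthogonal complement. This splits $\sE_c$ into two summands, compatibly with the Hodge decomposition and all $\theta_\xi$. A summand with nonzero $(1,0)$ part contains all of $\sE_c^{0,1}$. So exactly one summand has nonzero $(1,0)$ part, and the other is zero. Now $V_0$ is a rational $G$-module whose $\bQ_p$-span contains $I_0$. So every faithful character of the cyclic group occurs in it. Conclude that $\sE_c\subset V_0\otimes\bC$. Thus $\sP_0$ is an immersion, and the branch is nondegenerate.

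\subsection{Branches of Schwarz type}
Now each $\sE_c$ has a single Hodge type. So $\Gamma_0$ preserves a definite Hermitian form on it. As $\Gamma_0$ also preserves a lattice in $\bigoplus_c\sE_c$, it acts there through a finite group. A finite index subgroup of $\Gamma_0$ therefore fixes $I_0$ pointwise, and so fixes the restriction of $\phi$ to $\ker(\phi_0)$. Two lifts of $\phi_0$ with the same restriction to $\ker(\phi_0)$ differ by a 1-cocycle of $G$ in $F_0$. As $H^1(G,F_0)$ is finite, \eqref{stat} shows that the branch is stationary.

If $d=2$, then $\mu_1=r/2\notin\{1,r-1\}$. So $d\ge3$ and $p\ge5$, and we must show $r\le6$. Put $x_i=\langle ca_i/d\rangle$. Either the $x_i$ or the $1-x_i$ sum to 1. In both cases
$$\sum_{i=1}^r x_i(1-x_i)\le1-\frac1r.$$
Average this over $c$. Then $x_i$ runs evenly over the fractions with some exact denominator $e\ge2$. Apply M\"obius inversion to $\sum_{b=0}^{e-1}\frac be(1-\frac be)=\frac16(e-\frac1e)$. If $\ell_1,\dots,\ell_\nu$ are the primes dividing $e$, the mean of $x_i(1-x_i)$ is
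$$\frac16\Bigl(1-\frac{(-1)^\nu\ell_1\cdots\ell_\nu}{e^2}\Bigr).$$
This is at least $\frac5{36}$, since $e\ge6$ when $\nu$ is even. So $\frac{5r}{36}\le1-\frac1r$, that is, $(5r-6)(r-6)\le0$. \qed

\section{Nonabelian Frattini kernels and triangle covers}\label{secTri}

\begin{prop}\label{triangle}
Assume $F_0$ is nonabelian. A degenerate branch has triangle type. A branch of triangle type is stationary, and has $r<r(p)$.
\end{prop}

\S\ref{count} proves the second statement. The first takes \S\ref{curveB}--\S\ref{rh}.

\subsection{Pullbacks from three branch points}\label{count}
Let $m_0,m_1,m_\infty$ be positive integers with $\sum1/m_l<1$. Let $f$ be a rational function of degree $n$. Let $\bz(f)$ be the set of points over some $l\in\{0,1,\infty\}$ whose multiplicity is not divisible by $m_l$. Suppose $|\bz(f)|=r$, and let $\tau$ be the number of other points over $\{0,1,\infty\}$. Let $\sF$ be the variety of rational functions with the same multiplicities over $0,1,\infty$ as $f$. Denote the space of $r$-element subsets of $\bP^1_z$ by $U_r$.

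\begin{lem}\label{fam}
If the $m_l$ are prime to $p$, then $\tau\le n-r/(r(p)-1)$. If $\tau=n-1$, then $f'\mapsto\bz(f')$ maps each irreducible component of $\sF$ dominantly to $U_r$.
\end{lem}

\begin{proof}
After reordering, $(m_l)$ is entrywise at least one of the triples $(m'_l)=(3,3,3)$, $(2,4,4)$, $(2,3,6)$. We may take the first if $p=2$ and the second if $p=3$. So $m'_l\le r(p)-1$. If $r_l$ points of $\bz(f)$ lie over $l$, then
$$\tau\le\sum_l\frac{n-r_l}{m'_l}=n-\sum_l\frac{r_l}{m'_l}\le n-\frac r{r(p)-1}.$$

Suppose $\tau=n-1$. In a general coordinate, write $f'=c_0P_0/P_\infty$ and $f'-1=c_1P_1/P_\infty$ with $P_l$ monic. The identity $c_0P_0-c_1P_1=P_\infty$ imposes $n+1$ equations on $r+n-1$ roots and two scalars. So each component of $\sF$ has dimension at least $r$.

Fix a finite Galois cover $Y\to\bP^1$ branched only over $0,1,\infty$, with ramification indices $m_l$. Its genus is at least 2. Given $\bz(f')$, there are finitely many possibilities for a component $X\to\bP^1_z$ of its pullback by $f'$. By de Franchis' theorem there are finitely many nonconstant maps $X\to Y$, and the induced map determines $f'$. So $\sF\to U_r$ has finite fibers, and each component dominates.
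\end{proof}

Suppose the branch has triangle type. The branch cycles over $0,1,\infty$ have finite orders $m_l$, necessarily prime to $p$. Since $\tG/N$ has no abelian subgroup of finite index, $\sum1/m_l<1$. By \eqref{hyp} the branch set of $\phi$ is $\bz(f)$, so $\tau=n-1$. Lem.~\ref{fam} gives $r<r(p)$.

Take a component of $\sF$ through $f$. Its fundamental group has image of finite index in $\pi_1(U_r)$. The pullback covers form a family over it, so that image fixes the conjugacy class of $\phi\bmod N$. Finally, $\tG$ embeds with finite index in $G\times\tG/N$. So the class of $\phi$ has finite orbit, and the branch is stationary.

\subsection{A curve on which all period maps are constant}\label{curveB}
For the rest of this section assume the branch is degenerate. Choose $t_0\in\sT$ where every $\sP_j$ has its maximal rank, and where the $r-3$ cross-ratio coordinates are algebraically independent over $\bQ$. This excludes only countably many proper analytic subsets. The fiber of $\sP_j$ is smooth at $t_0$. Let $L_j$ be its irreducible component through $t_0$. Then $\dim(L_j)\ge1$.

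Let $\Gamma^j\le\Gamma_{k(j)}$ consist of the elements that fix each puncture and act trivially on $H^1(X_j,\bZ/3)$. The period map is algebraic on the smooth variety $\sT/\Gamma^j$. So $L_j$ lies over a component $Z_j$ of an algebraic fiber, and $V_j$ has trivial monodromy on $Z_j$. By (\ref{Vprop}c), $V_j$ also has trivial monodromy on $Z_{j+1}$. By the theorem of the fixed part, $\sP_j$ is constant on $L_{j+1}$. So $L_{j+1}\subset L_j$, and for dimension reasons $L_j=L_{j_0}$ for all $j\ge j_0$.

Choose a smooth connected affine curve $B$, with a nonconstant map to the smooth part of that fiber for $j_0$, passing through the image of $t_0$. Its universal cover $\tilde B$ maps to $L_{j_0}$, so every $\sP_j$ is constant on $\tilde B$. Shrink $B$ so that a constant base point on $\bP^1_z$ avoids the branch points. This gives a homomorphism $\pi_1(B)\to\Gamma$. The elements landing in $\Gamma_{k(j)}$ preserve the polarized Hodge structure $\sP_j(t_0)$, so they act on $V_j$ through a finite group. Therefore, for each $j$:
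\begin{equation}\label{fin}
\text{A finite index subgroup of $\pi_1(B)$ lies in $\Gamma_j$ and fixes $I_j$ pointwise.}
\end{equation}

\subsection{Maps to a fixed curve}
Here is Arapura's theorem (\cite{Ar97}; see \cite[Thm.~3.6]{Di07} and \cite{ACM13}). Let $\sX$ be a smooth connected quasi-projective variety. The characters $\chi:\pi_1(\sX)\to\bC^*$ with $H^1(\sX,\chi)\ne0$ form a Zariski closed set $\Sigma(\sX)$. Each of its positive dimensional components is a translate of $h^*\Hom(\pi_1(Y),\bC^*)$, for a morphism $h$ from $\sX$ onto a smooth curve $Y$.

Fix $j$, and replace $B$ by the finite unramified cover given by \eqref{fin}. The curves $X_{j,t}$ then form a smooth projective family $\sX\to B$ with a section. So $\pi_1(\sX)=\pi_1(X_j)\rtimes\pi_1(B)$.

\begin{lem}\label{pencil}
After a further finite unramified base change, there is a morphism $h:\sX\to Y'_j$ to a smooth projective curve such that, on each fiber, $I_j\subset h^*H^1(Y'_j,\bQ_p)$.
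\end{lem}

\begin{proof}
Let $\hat F$ be the group of continuous characters $F_j\to\bC^*$. It is a product of copies of $\bQ_p/\bZ_p$. View its elements as characters of $\pi_1(X_j)$. By \eqref{fin}, $\pi_1(B)$ fixes each of them. So for $1\ne\chi\in\hat F$ it acts on $H^1(X_j,\chi)$. This space has dimension $2g(X_j)-2$, independent of $\chi$.

Let $U_\chi\subset H^1(X_j,\chi)$ be the subspace of vectors with finite orbit. We claim $U_\chi\ne0$. Choose $j'$ so that $\chi$ factors through $F_j/F_{j'}$. Then $H^1(X_j,\chi)$ is an eigenspace for $F_j/F_{j'}$ in $H_{j'}\otimes\bC$. The vectors of $H_{j'}$ fixed by some finite index subgroup of $\pi_1(B)$ form an $F_j/F_{j'}$-submodule. By \eqref{fin} its $\bQ_p$-span contains $I_{j'}$. By Lem.~\ref{gp}, every character occurs in it. This proves the claim.

The group $\pi_1(B)$ acts on $U_\chi$ through a finite group. By Jordan's theorem, this has an abelian subgroup whose index is bounded independently of $\chi$. A finitely generated group has finitely many subgroups of bounded index. So after one base change, $\pi_1(B)$ has an eigenvector in every $U_\chi$. Extend $\chi$ to a character $\tilde\chi$ of $\pi_1(\sX)$, using the inverse of the eigencharacter on $\pi_1(B)$. Since $H^0(X_j,\chi)=0$, the Hochschild--Serre sequence gives
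$$H^1(\sX,\tilde\chi)=H^1(X_j,\tilde\chi)^{\pi_1(B)}\ne0.$$

So every nontrivial element of $\hat F$ is the restriction of an element of $\Sigma(\sX)$. By Arapura's theorem, $\hat F$ is a finite union of points and cosets of subgroups $\hat F\cap T$. Here $T$ is the restriction to $\pi_1(X_j)$ of a torus $h^*\Hom(\pi_1(Y),\bC^*)$. By B.~H.~Neumann's lemma on coverings by cosets, one of these subgroups has finite index. As $\hat F$ is divisible, $\hat F\subset T$. Taking $p$-adic Tate modules gives $I_j\subset h^*H^1(Y,\bQ_p)$. In particular $h$ is nonconstant on the fibers, so $Y$ is projective.
\end{proof}

\subsection{Descending the whole tower}\label{descend}
All base changes were unramified, so $\tilde B$ has not changed. Fix $t\in\tilde B$ and $j\ge1$. Then $\dim(I_j)\ge3$, by Schreier's formula.

Say $I_j$ \emph{descends} to a subfield of finite index in $\bC(X_{j,t})$ if it lies in the pullback of the cohomology of the corresponding curve. There is a smallest such subfield. To see this, let $M\subset H_j$ be the smallest Hodge substructure whose $\bQ_p$-span contains $I_j$. Let $\omega_1,\dots,\omega_m$ be a basis of $M^{1,0}$; here $m\ge2$. Then $I_j$ descends exactly when all $\omega_i$ do. With $x=\omega_2/\omega_1$, that happens exactly for the subfields containing
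$$K_j=\bC(x,\omega_1/dx,\dots,\omega_m/dx).$$

Since $I_j$ is $G_j$-stable, so is $K_j$. Since $I_j\subset I_{j+1}$, the formula gives $K_j\subset K_{j+1}$. By Lem.~\ref{pencil}, $K_j$ is the smallest subfield of $\bC(Y'_j)$ to which $(h^*)^{-1}(I_j)$ descends. This subspace does not vary with $t$. Thus:
\begin{equation}\label{const}
\text{The curve $Y_j$ with function field $K_j$ is independent of $t$, and has genus $\ge2$.}
\end{equation}

Put $K=\bigcup_jK_j$. The fields $K_j^{G_j}$ form an increasing chain of subfields of finite index in $\bC(z)$. So they stabilize, and by L\"uroth's theorem $K^{\tG}=\bC(w)$ with $w=f(z)$. The kernel of the action of $\tG$ on $K$ acts trivially on all $I_j$. By Lem.~\ref{gp} it lies in $N$. So $K^N/\bC(w)$ is Galois with group $\tG/N$. Its pullback by $f$ is the $\tG/N$-cover that $\phi$ defines at $t$.

Suppose $f$ has multiplicity $e$ at a point. The inertia generator there is conjugate to the $e$th power of the inertia generator at its image. So $K^N/\bC(w)$ has finitely many branch points $w_1,\dots,w_s$, with finite inertia orders $m_1,\dots,m_s\ge2$. As $\tG/N$ is infinite, $s\ge3$. By \eqref{hyp}, the $r$ branch points on $\bP^1_z$ are exactly the points over some $w_l$ with multiplicity not divisible by $m_l$.

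\subsection{The target has three branch points}\label{rh}
Put $n=\deg(f)$. Let $\tau$ be the number of remaining points over $w_1,\dots,w_s$. Let $b$ be the degree of the part of the ramification divisor of $f$ not lying over these.

We first choose $t$. The $w_l$ are among the branch points of $Y_j\to Y_j/G_j$ for $j$ large. By \eqref{const}, the marked line $(\bP^1_w,\{w_l\})$ has only countably many isomorphism types as $t$ varies. If $b=0$, then $f$ is branched only over the $w_l$, and there are countably many such covers. Since $B$ maps nonconstantly to moduli, $b=0$ for only countably many $t$. Also, the cross-ratios are algebraically dependent for only countably many $t$, as they are independent at $t_0$. Choose $t$ with $b\ge1$ and independent cross-ratios.

Put three of the $w_l$ at $0,1,\infty$. The $w_l$ and the other critical values of $f$ generate a field of transcendence degree at most $s+b-3$. After a change of $z$, both $f$ and its $r$ marked points are defined over the algebraic closure of that field. So
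\begin{equation}\label{trdeg}
r\le s+b.
\end{equation}
Riemann--Hurwitz gives $b=r+\tau-2-(s-2)n$. Each of the $\tau$ points has multiplicity at least 2, so $r+2\tau\le sn$. Together these give $2b\le r-4-(s-4)n$. By \eqref{trdeg},
$$b\le-(s-4)(n-1).$$
As $b\ge1$, this forces $s=3$. Now \eqref{trdeg} reads $\tau\ge n-1$. As in \S\ref{count}, the $m_l$ are prime to $p$ and $\sum1/m_l<1$. So Lem.~\ref{fam} gives $\tau<n$. Hence $\tau=n-1$, and the branch has triangle type. This completes the proof of Prop.~\ref{triangle}. \qed

\section{Definition fields and conclusion of the dichotomy}\label{secEnd}

The next lemma uses the Frobenius argument of \cite[Thm.~6.1]{BF02}.

\begin{lem}\label{fields}
The definition fields along a stationary branch have unbounded degree.
\end{lem}

\begin{proof}
The fields increase with $k$. If their degrees are bounded, they all lie in one number field $K$. Take the branch points and the base point rational over $K$. The absolute Galois group of $K$ acts on the profinite completion of $\Pi$, and preserves the braid orbit of the class of each $\phi_k$. By \eqref{stat}, the projective limit of these orbits is finite. After enlarging $K$, every Galois element $\sigma$ satisfies $\phi\circ\sigma=g_\sigma\phi g_\sigma^{-1}$ for some $g_\sigma\in\tG$. So $\sigma$ preserves $\ker(\phi_0)$, which gives a model of $X_0$ over $K$. On the nonzero subspace $I_0$ of its first cohomology, $\sigma$ acts as an element of the finite group $G$. This contradicts Weil's theorem on Frobenius eigenvalues at a prime of good reduction not dividing $p$.
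\end{proof}

\begin{proof}[Proof of Thm.~\ref{dich}]
By Prop.~\ref{schwarz} and Prop.~\ref{triangle}, a branch of either type is stationary and has $r<r(p)$. Every other branch is nondegenerate, so Cor.~\ref{nondeg} applies to it. Lem.~\ref{fields} gives the statement on definition fields.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}(a) and (b)]
Each level has finitely many components. If a component is not of general type, neither is the component below it. Also, the lower definition field is contained in the upper one. So if (a) or (b) fails, K\"onig's lemma gives a branch with no member of general type. In case (b), its definition fields all have degree at most $\delta$. By Thm.~\ref{dich} the branch is stationary, which is impossible in both cases.
\end{proof}

\section{Towers with a unirational component at every level}\label{secEx}

This section proves Thm.~\ref{main}(c). We first need $\tG$-covers with three branch points.

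\subsection{Lifting branch cycles through all levels}
Trivial quotient modules are what obstruct lifting in a Modular Tower (\cite{FK97}, \cite{We05}). The next lemma is a form of that principle which treats all levels together.

\begin{lem}\label{lift}
Let $E$ be an open normal pro-$p$ subgroup of $\tG$ with $F_0=E$ or $F_0=\Phi(E)$. Put $M=E/\Phi(E)$. Suppose neither $M$ nor $\bigwedge^2M$ has a nonzero quotient with trivial action. Then any tuple of $p'$ elements that generates $G$ and has product 1 lifts to a tuple in $\tG$ with the same orders and product 1.
\end{lem}

\begin{proof}
Take any lifts $g_1,\dots,g_s$ of the same orders. Let $A=A_1/A_2$ be abelian, with $A_2\le A_1$ closed normal subgroups of $\tG$. Conjugate each $g_i$ by some $a_i\in A_1$. Modulo $A_2$, this multiplies the product by $\sum_i(1-g'_i)a'_i$, where the prime denotes conjugation by $g_1\cdots g_{i-1}$. The $g'_i$ generate $\tG$, so these sums fill out $[A,\tG]$.

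The group $E$ is free pro-$p$. Let $E^{(n)}$ be its lower central series. First take $A=F_0/E^{(2)}\cong E^{\ab}$. The hypothesis on $M$ and Nakayama's lemma give $[A,\tG]=A$. So we can move the product into $E^{(2)}$. Since $E^{(2)}/E^{(3)}\cong\bigwedge^2E^{\ab}$, the other hypothesis gives $E^{(2)}=[E^{(2)},\tG]$.

Suppose the product lies in $[E^{(n)},\tG]$, with $n\ge2$. The group $E^{(n)}/E^{(n+2)}$ is abelian. So conjugating by elements of $E^{(n)}$ moves the product into $E^{(n+2)}\le[E^{(n+1)},\tG]$. These conjugations converge, and the limit tuple has product 1.
\end{proof}

Each example below gives generators $g_0,g_1,g_\infty$ of $\tG$ with product 1. In each, $G$ is centerless and $p$-perfect, with $O_{p'}(G)=1$.

\begin{exmp}[$p=3$, orders $(2,5,5)$]\label{exA5}
Take $G=A_5$ and $E=F_0$. Then $M$ is the second syzygy of the trivial module \cite[Lem.~2.3]{Fr95}. The projective covers of the simple modules of dimensions 1 and 4 are uniserial, with factors $1,4,1$ and $4,1,4$. So $M$ is the simple module of dimension 4. The Brauer character of $\bigwedge^2M$ is the sum of the two irreducible ones of degree 3. So Lem.~\ref{lift} applies. The 5-cycles $(1\,2\,3\,4\,5)$ and $(2\,1\,3\,4\,5)$ generate $A_5$, lie in different classes, and have product of order 2. Lift the resulting triple.
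\end{exmp}

\begin{exmp}[$p\equiv1\bmod6$, orders $(2,3,6)$]
Take $G=\bZ/p\rtimes\mu_6$, so $\tG=\bZ_p\rtimes\mu_6$. Let $g_0$ be $x\mapsto-x$ and let $g_1$ be $x\mapsto\omega x+1$, with $\omega$ of order 3.
\end{exmp}

\begin{exmp}[$p\equiv5\bmod6$, orders $(2,3,7)$]
The group $H=\PSL_2(13)$ has order prime to $p$. It has generators $h_0,h_1,h_\infty$ of orders $2,3,7$ with product 1 \cite{Ma69}. It has an integer valued orthogonal irreducible character of degree 14, with values $-2,-1,0$ on these \cite{Atlas}. Let $M$ be the corresponding $\bF_p[H]$-module and $G=M\rtimes H$. Then $\tG=E\rtimes H$, with $E$ free pro-$p$ and $F_0=\Phi(E)$ \cite[\S5.2]{BF02}. Lem.~\ref{lift} applies, since the character is orthogonal.

The spaces $(1-h_l)M$ have dimensions $8,10,12$. So the lifts of $(h_l)$ to $G$ with the same orders and product 1 form a space of dimension $30-14=16$. Those conjugate under $M$ to $(h_l)$ form a subspace of dimension 14. Any other lift generates $G$, by Schur--Zassenhaus and the irreducibility of $M$. Lift it to $\tG$.
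\end{exmp}

\subsection{Three families of rational functions}
Let $P_i,R_i$ denote general polynomials of degree $i$. Consider these functions $f$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$r$&$f$&$n$&over $0$&over $1$&over $\infty$\\ \hline
4&$P_1^2/R_2$&2&$2$&$1,1$&$1,1$\\
5&$P_2^2/(P_2^2-P_1R_1^3)$&4&$2,2$&$3,1$&$1,1,1,1$\\
6&$P_3^2/(P_3^2-R_2^3)$&6&$2,2,2$&$3,3$&$1,1,1,1,1,1$\\ \hline
\end{tabular}
\end{center}

For $p=3$ use the first row. For $p\ge5$ use any row. Pull back by $f$ the $G_k$-cover with branch cycles $g_0,g_1,g_\infty$.

The pullback is connected. Otherwise $f$ would factor through a subcover of degree greater than 1. As $f$ has simple poles, that subcover would be unramified over $\infty$. But the conjugates of $g_\infty$ generate $G_k$, because $g_0$ and $g_1$ have coprime orders.

The pullback is branched exactly at the $r$ simple points in the table. Its branch cycles lie in the classes of $g_1$ and $g_\infty$, and this defines $\bfC$. In each row $\tau=n-1$. So Lem.~\ref{fam}, applied to the triple $(2,3,7)$, shows that these $r$ points are general in $U_r$. Thus an open subset of the affine space of coefficients maps dominantly to a component of $\sH_k$, for every $k$. This proves Thm.~\ref{main}(c). \qed

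In Ex.~\ref{exA5}, $\bfC$ is the rational union of classes $\bfC_{5_+^25_-^2}$ that \cite[\S5.5]{BF02} studies for $p=2$. For $p=2$, Thm.~\ref{main}(a) says that all high components have genus at least 2. For $p=3$, the same group and classes have a genus 0 component at every level.

\appendix

\section{Classes in a normal $p'$ subgroup}\label{appA}

Suppose only $r'<r$ of the classes lie outside $O_{p'}(G)$. Put $\bar G=G/O_{p'}(G)$. Then $G_k$ is the fiber product of $G$ and $\bar G_k$ over $\bar G$ \cite[\S5.7]{BF02}. A branch $\{\sH'_k\}$ maps onto a branch $\{\sH''_k\}$ for $\bar G$ with $r'\ge3$ branch points. The latter satisfies \eqref{hyp}. If $r'=3$ it consists of points, and is stationary.

\begin{prop}
If $\{\sH''_k\}$ is stationary, so is $\{\sH'_k\}$. Otherwise, for $k$ large, $\sH'_k$ has general type exactly when the components of a general fiber of $\sH'_k\to\sH''_k$ do. From some level on, these components do not change birationally.
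\end{prop}

\begin{proof}
The classes of $\phi_0$ and of the image of $\phi_k$ in $\bar G_k$ determine the class of $\phi_k$ up to at most $|G|$ choices. This gives the first statement. It also bounds the degrees of the fibers over those at level 0, which gives the last. If $\{\sH''_k\}$ is not stationary, Thm.~\ref{dich} shows that $\sH''_k$ has general type for $k$ large. Kodaira dimension is additive in a fibration over a base of general type \cite{Vi83}. Apply this to the Stein factorization.
\end{proof}

\begin{exmp}[Hypothesis \eqref{hyp} is needed for every $r\ge7$]
Take $G=A_5\times S_3$ and $p=5$. Use $r-3$ classes of 3-cycles in $A_5$, and two transpositions and a 3-cycle in $S_3$. Every level is nonempty. To see this, start from $(x,x^{-1},y,y^{-1})$ with $x,y$ order 3 generators of the Frattini cover of $A_5$. Lengthen it by repeatedly replacing an entry $g$ with $g^{-1},g^{-1}$. The $S_3$-cover is determined by its branch points and their classes. So moving the last branch point alone traces a rational curve, and every component at every level is uniruled.
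\end{exmp}

\section{What is left of the Main Problem?}\label{appB}

Bailey and Fried ask for two more things. One is an explicit level beyond which the components have general type. Our proof uses compactness, and gives no formula for that level.

The other is that $\sH_k(K)$ be empty for $k$ large, when $K$ is a number field. For $r=4$ this is \cite{CT12}. We do not prove it for $r\ge5$. Thm.~\ref{main}(b) does supply the hypothesis of the Bombieri--Lang conjecture for every high component that could contain a $K$ point. That conjecture would then show that $K$ points are not Zariski dense in any of them. A proof of it was announced in December 2026, as reported in \cite{Tu26}. Nothing here depends on that announcement.

\end{document}
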